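\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\im{\mathrm{i}}
\def\e{\mathrm{e}}
\def\id{\,\mathrm{d}}
\def\ve{\varepsilon}
\def\cO{\mathcal{O}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Small breathers and the sine-Gordon equation]{Rigidity of the sine-Gordon equation among\\ Klein--Gordon equations with small breathers:\\ Odd nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Breathers are time-periodic, spatially localised solutions of nonlinear wave equations. The sine-Gordon equation has long been believed to be the only analytic Klein--Gordon equation on the line with breathers of arbitrarily small amplitude, but the rigorous results in this direction are perturbative or generic. We prove this uniqueness, for single-bump breathers, in a large and explicit class of odd nonlinearities. The class contains every odd entire function of exponential type with alternating Taylor coefficients and non-zero linear and cubic terms. We first show that a sequence of small breathers forces the connection coefficients of a certain difference equation to vanish identically in the frequency. We then use the Mellin transform to follow these coefficients along a branch of solutions of an elliptic problem, up to frequencies at which they can be computed exactly. The results are applied to the cubic, $\phi^6$ and double sine-Gordon equations and to saturating nonlinearities.
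\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with nonlinear Klein--Gordon equations
\begin{equation}\label{KG}
u_{tt}-u_{xx}+F(u)=0,\qquad x,t\in\mathbb R,
\end{equation}
in which $F$ is odd and real-analytic near the origin, with $F'(0)=1$ and $F'''(0)<0$. We shall describe $F$ through its values on the imaginary axis:
\[
G(s)=-\im F(\im s)=s+g_3s^3+g_5s^5+\cdots,\qquad g_3>0.
\]

A \emph{breather} is a non-zero real solution of \eqref{KG}, periodic in $t$, such that $x\mapsto(u,u_x)$ is continuous with values in $H^1\times L^2$ of the period circle and tends to zero as $x\to\pm\infty$. We say that \eqref{KG} \emph{has small single-bump breathers} if there is a sequence of breathers with bounded periods whose envelopes $A(x)=\max_t|u(x,t)|$ tend to zero uniformly and satisfy
\begin{equation}\label{bump}
A(x_2)\ge\sigma\min(A(x_1),A(x_3)),\qquad x_1<x_2<x_3,
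\end{equation}
with a fixed $\sigma\in(0,1)$. This is a variant of the single-bump condition of \cite{GGSZ}. The classical example is $F(u)=\sin u$, with the breathers
\begin{equation}\label{SG}
u=4\arctan\left(\frac{\ve\cos\omega t}{\cosh\ve\omega x}\right),\qquad\omega=(1+\ve^2)^{-1/2}.
\end{equation}
It is a long-standing question whether, up to scaling, there is any other example. The difficulty is that every equation \eqref{KG} has a formal breather to all orders in $\ve$, so any obstruction is exponentially small.

Segur and Kruskal \cite{SK} identified such an obstruction by a formal argument. Gomide, Guardia, Seara and Zeng \cite{GGSZ} made this rigorous for odd analytic $F$. They proved that there are no small single-bump breathers if a certain Stokes constant is non-zero, and that this holds for generic $F$. The constant has to be evaluated separately for each given equation, and the theorem says nothing about the hypersurface of nonlinearities on which it vanishes. Kowalczyk and Martel \cite{KM} recently described the possible shapes of breathers of small energy.

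Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{D1,D2} considered deformations $F(u)=\sin u+\eta\Delta(u)+\cO(\eta^2)$. They showed by perturbation theory in $\eta$ that the family \eqref{SG} persists only for trivial $\Delta$. Kichenassamy \cite{K} expanded decaying solutions in exponentials of $x$. He found that the coefficients have poles as functions of the frequency, and that the absence of these poles singles out the sine-Gordon equation. For odd $F$, however, the poles lie at frequencies $\omega>1$, where there are no small breathers. As far as we know, their absence has not been deduced from the existence of breathers.

We supply this link. Our main result, Theorem \ref{main}, applies when $G$ continues analytically to an interval $[0,\rho)$ on which $G(s)/s$ increases to infinity, and one of the following holds:
\begin{align}
&\rho=\infty\quad\text{and}\quad G(s)\le C\e^{Cs};\label{Ha}\\
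&\rho<\infty\quad\text{and}\quad C^{-1}\le(\rho-s)^{q+1}G'(s)\le C\quad\text{for some }q>0.\label{Hb}
\end{align}
It states that, in this class, \emph{equation \eqref{KG} has small single-bump breathers if and only if $F(u)=\nu^{-1}\sin\nu u$ for some $\nu>0$.} We assume neither closeness to the sine nor the non-vanishing of a Stokes constant, and no numerical computation is involved. With no condition on $G$ away from the origin, we also prove that a single sequence of small single-bump breathers always extends to an analytic family.

One step of our approach resembles the treatment of linear difference equations with polynomial coefficients by Nemes \cite{N}, which builds on work of Olde Daalhuis \cite{OD}. There, a Mellin--Borel transform replaces infinitely many Borel singularities by finitely many, and the connection coefficients are read off from the late terms of the formal solutions. Here, passing to a principal part replaces the infinite row of complex singularities of a breather by a single one. The Laurent coefficients at this singularity satisfy an inhomogeneous difference equation of rank one. Splitting its solution at the least term shows that the connection coefficients are holomorphic at $\ve=0$. We read connection coefficients from late terms as in \cite{N,OD}, but use none of their theorems. For ordinary differential equations, the relation between homoclinic orbits, Stokes constants and convergence of formal series is studied in \cite{T,BGLP}.

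The sections are arranged as follows. Section \ref{sec2} continues small breathers into the complex plane. Section \ref{sec3} introduces the difference equation and constructs the analytic family. In Section \ref{sec4}, we continue this family to $\omega>1$ as a branch of positive solutions of an elliptic problem. The rigidity theorems are proved in Section \ref{sec5} and applied in Section \ref{sec6}. Section \ref{sec7} lists the cases that remain open, and an appendix contains a fixed-point construction.

\section{Small breathers and their analytic continuation}\label{sec2}

We first fix the notation. By scaling $u$, we assume throughout Sections \ref{sec2}--\ref{sec4} that $g_3=\frac16$, so that
\[
N(u)=F(u)-u=-\tfrac16u^3+\cO(u^5).
\]
Scaling $x$ and $t$ by the frequency $\omega$ makes the period $2\pi$. With $\lambda=\omega^{-2}$ and $u=\sum_nu_n(x)\e^{\im nt}$, equation \eqref{KG} becomes
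\begin{equation}\label{modes}
u_{xx}-u_{tt}=\lambda F(u),\quad\text{that is,}\quad u_n''+k_n^2u_n=\lambda N(u)_n,\quad k_n=\sqrt{n^2-\lambda}.
\end{equation}
Functions of $t$ are measured in the algebra norm $\|u\|=\sum_n|u_n|$, and $\cO$-terms refer to this norm. We call $u$ \emph{symmetric} if $u(x,-t)=u(x,t)=-u(x,t+\pi)$. Finally, set
\[
S(x)=\ve\sech\ve x,\qquad x_*=\frac{\pi\im}{2\ve},\qquad E(x)=\e^{-\ve\Re x},\qquad W(x)=\ve+\frac1{|x-x_*|}+\frac1{|x+x_*|}.
\]

We state three propositions and prove them afterwards. The first says that a small decaying solution is essentially determined by its leading term.

\begin{proposition}\label{uniq}
For each integer $k\ge1$, there is a $\delta>0$ with the following property. Let $\lambda=k^2+\ve^2$ with $0<\ve<\delta$. Let $u$ and $\widetilde u$ be complex solutions of \eqref{modes} on $[x_0,\infty)$, of norm at most $\delta$, such that $u,\widetilde u=\cO(\e^{-\ve x})$ and $u-\widetilde u=o(\e^{-\ve x})$. Then
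\[
\|u(x)-\widetilde u(x)\|\le2\e^{-(x-x_0)/2}\sum_{|n|<k}|u_n(x_0)-\widetilde u_n(x_0)|,\qquad x\ge x_0.
\]
\end{proposition}

The second describes this solution up to a bounded distance from the poles $\pm x_*$ of $S$. Estimates of this kind are familiar from \cite{GGSZ}; a proof is given in Appendix \ref{app}.

\begin{proposition}\label{sector}
For each $B\ge2$, there are constants $R_0$ and $C$ such that, for $\lambda=1+\ve^2$ and $0<\ve<1/R_0$, equation \eqref{modes} has a symmetric solution that is holomorphic in the sector
\[
\Omega=\left\{|\Im x|<\left(\frac\pi{2\ve}-R_0\right)\left(1+\frac{\ve\Re x}B\right)\right\}
\]
and satisfies there
\begin{equation}\label{approx}
\|u(x)-4S(x)\cos t\|\le CW(x)^3E(x)^2.
\end{equation}
\end{proposition}

The third shows that a small breather is single-valued around these poles.

\begin{proposition}\label{cont}
Consider a sequence of small single-bump breathers. After finitely many terms are discarded and the periods are suitably chosen, each has $\lambda=1+\ve^2$ with $\ve>0$, and $\ve\to0$ along the sequence. After a translation in $x$ and $t$, each is symmetric and has the form $U(x-x_*,t)$. The function $U(z)$ is holomorphic outside the discs $|z-2lx_*|<R_1$, $l\in\mathbb Z$, tends to zero as $\Re z\to\pm\infty$, and satisfies
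\begin{gather}
U(-z)=U(z+2x_*)=\overline{U(\overline z)}=-U(z),\label{Usym}\\
U(z)=-4\im z^{-1}\cos t+\cO(|z|^{-2}+\ve),\qquad R_1\le|z|\le1/\ve.\label{Uest}
\end{gather}
The radius $R_1$ and the implied constant do not depend on the breather.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{uniq}]
Put $w=u-\widetilde u$ and $f=\lambda(N(u)-N(\widetilde u))$, so that $\|f\|\le C(\|u\|+\|\widetilde u\|)^2\|w\|$. For $|n|\ge k$, no non-zero solution of the homogeneous equation is $o(\e^{-\ve x})$. Hence
\begin{equation}\label{volterra}
w_n(x)=\int_x^\infty\frac{\sin k_n(y-x)}{k_n}f_n(y)\id y,
\end{equation}
and the kernel is bounded by $(y-x)\e^{\ve(y-x)}$. For $|n|<k$, we have $\lambda-n^2\ge1$. Then $w_n$ is the sum of $w_n(x_0)\e^{-|k_n|(x-x_0)}$ and the integral of $f_n$ against the Dirichlet Green function of $[x_0,\infty)$, which is bounded by $\e^{-|x-y|}$.

By these formulae, if $w=\cO(\e^{-sx})$ with $s\ge\ve$, then the same holds with $s$ replaced by $\min(s+2\ve,\frac12)$. Thus $Y=\sup_x\e^{(x-x_0)/2}\|w(x)\|$ is finite. The same formulae now give $Y\le\sum_{|n|<k}|w_n(x_0)|+C\delta^2Y$, and the claim follows.
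\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
Replacing each period by a multiple, we may assume that $1\le\lambda\le C$. Let $P(u)=-2\int_0^uN$, so that $P(u)\ge u^4/13$ for small real $u$. We have
\begin{equation}\label{energy}
\sum_n\left(|u_n'|^2+(n^2-\lambda)|u_n|^2\right)+\frac\lambda{2\pi}\int_0^{2\pi}P(u)\id t=0,
\end{equation}
because the left-hand side is constant by \eqref{modes} and tends to zero at infinity. In particular, $\sum n^2|u_n|^2\le\lambda\sum|u_n|^2$. Therefore $\|u(x)\|$, $A(x)$ and the $L^2$ norm of $u(x)$ are uniformly comparable.

Let $k$ be the largest integer with $k^2<\lambda$, and put $\ve^2=\lambda-k^2$, $\theta=\max_x\|u(x)\|$ and $\Theta=\sum_{|n|\le k}|u_n|^2$. By \eqref{energy}, $\|u\|^4\le C\Theta$. By \eqref{modes}, $|u_n|\le C\theta^3/\ve^2$ for $|n|\le k$. Hence $\ve^2\le C\theta\to0$, and eventually $k\ge1$.

Identity \eqref{energy} now also gives $\|u\|^2\le C\Theta$, so that $\Theta''\ge2\ve^2\Theta-C\Theta^2$. By comparison, $\Theta=\cO(\e^{-4\ve x/3})$ as $x\to+\infty$, and thus $N(u)=\cO(\e^{-2\ve x})$. Solving \eqref{modes} as in the preceding proof, we find that
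\[
u=\e^{-\ve x}\left(\alpha\e^{\im kt}+\overline\alpha\e^{-\im kt}\right)+\cO(\e^{-2\ve x}).
\]
Letting $x_0\to-\infty$ in Proposition \ref{uniq} shows that $\alpha\ne0$, and that small breathers with the same $\lambda$ and $\alpha$ coincide. Thus $u$ has period $2\pi/k$, and we may take $k=1$. We translate $u$ so that $\alpha=4\ve$. The same uniqueness shows that $u$ is symmetric, and that $u(2x_c-x,t)=\pm u(x,t)$ for some real $x_c$.

Choose $B\ge2$ with $\sech(B-1)<\sigma/2$. Since $u_0=0$, Proposition \ref{uniq} identifies $u$ with the solution in Proposition \ref{sector}. Applied for large $x_0$, it also gives $u(x+2x_*)=-u(x)$. By \eqref{approx},
\[
A(x)=4\ve\left(\sech\ve x+\cO(\ve^2)\right),\qquad x>-B/\ve.
\]
As $A(2x_c)=A(0)$, condition \eqref{bump} excludes $2x_c<-(B-1)/\ve$. Hence $\sech2\ve x_c=1+\cO(\ve^2)$, so $x_c$ is bounded. The sign in the reflection is $+$, because $u_1(0)$ and $u_1(2x_c)$ are both positive.

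For a large fixed $R_1$, the sector $\Omega$ contains the half-strip $\Re x\ge x_c$, $|\Im x|\le\pi/(2\ve)$, with the discs $|x-x_c\pm x_*|<R_1$ removed. The identities $u(2x_c-x)=u(x)$ and $u(x+2x_*)=-u(x)$ hold on the convex sets where both sides are defined. They therefore continue $u$ across the sides of this half-strip. Set $U(z)=u(z+x_c+x_*)$. Then \eqref{Usym} follows from these identities and the reality of $u$, and \eqref{Uest} follows from \eqref{approx}.
\end{proof}

\section{The difference equation and its connection coefficients}\label{sec3}

Fix a large $R\ge2R_1$. Let $\mathcal A$ be the Banach algebra of series $\sum_{j,n\in\mathbb Z}a_{j,n}z^{-j}\e^{\im nt}$ with norm $\sum|a_{j,n}|R^{-j}$, and let $\Pi$ be the projection onto the terms with $j\ge1$. Let $\mathcal H$ be the subspace of symmetric series in which only odd $j\ge1$ occur. For $h\in\mathcal H$ and small complex $\mu=\ve^2\ne0$, define
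\[
\widehat h(\zeta)=\sum_{j,n}a_{j,n}\frac{\zeta^{j-1}}{\Gamma(j)}\e^{\im nt},\qquad(\mathcal P_\mu h)(z)=\sum_{l\in\mathbb Z}(-1)^lh(z+2lx_*).
\]
The partial fraction expansion of $1/\sinh$ gives
\begin{equation}\label{period}
\mathcal P_\mu z^{-j}=\frac1{\Gamma(j)}\frac{\mathrm d^{j-1}}{\mathrm dz^{j-1}}\frac\ve{\sinh\ve z},\qquad\mathcal P_\mu h=2\ve\sum_{l=1,3,\ldots}\widehat h(l\ve)\e^{-l\ve z},
\end{equation}
where the series converges for $\Re(\ve z)>|\ve|R$. Thus the Borel transform $\widehat h$ interpolates the coefficients of $\mathcal P_\mu h$ in powers of $\e^{-\ve z}$. This resembles the Mellin--Borel correspondence.

The function $\ve/\sinh\ve z-1/z$ is holomorphic in $(\mu,z)$ and is $\cO(\mu)$ for $|z|\le4R$. By Cauchy's estimates, $\mathcal P_\mu z^{-j}-z^{-j}=\cO(\mu(2R)^{-j})$ for $|z|\le2R$. Hence $\mathcal P_\mu\colon\mathcal H\to\mathcal A$ is holomorphic in a full neighbourhood of $\mu=0$, and $\mathcal P_0$ is the inclusion.

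If $h$ is small, then $\mathcal P_\mu h$ is small outside the discs $|z-2lx_*|<R$, by the maximum principle. It solves \eqref{modes} with $\lambda=1+\mu$ if and only if
\begin{equation}\label{heq}
h_{zz}-h_{tt}-h=f,\qquad f=\mathcal F(h,\mu):=\mu h+(1+\mu)\Pi N(\mathcal P_\mu h).
\end{equation}
Indeed, \eqref{heq} says that each harmonic of the residual has no principal part. The residual is then entire, antiperiodic and decaying, so it vanishes. In terms of coefficients, \eqref{heq} is the difference equation
\begin{equation}\label{diff}
(n^2-1)a_{j,n}+(j-1)(j-2)a_{j-2,n}=f_{j,n},\qquad j=1,3,5,\ldots.
\end{equation}
We define its \emph{connection coefficients} by
\[
K_n(f)=\widehat f_n\big(\im\sqrt{n^2-1}\big),\qquad n=1,3,5,\ldots.
\]
These are bounded linear functionals on $\mathcal H$.

\begin{proposition}\label{Qprop}
There is a compact operator $Q$ on $\mathcal H$ such that $h,f\in\mathcal H$ satisfy \eqref{diff} if and only if $h=Qf$ and $K_n(f)=0$ for all $n$.
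\end{proposition}

This leads to the main result of the section, which uses $F$ only near the origin.

\begin{theorem}\label{family}
Suppose that \eqref{KG} has small single-bump breathers. Then there are symmetric functions $b_l(t,\mu)$, holomorphic in a fixed disc about $\mu=0$ and real for real $\mu$, with $b_0(t,0)=4\cos t$ and $\|\partial_t^2b_l\|\le C^{l+1}$, such that
\begin{equation}\label{series}
u=\sum_{l=0}^\infty b_l(t,\ve^2)\,\ve^{2l+1}\frac{\sech^{(2l)}(\ve x)}{(2l)!},\qquad\ve x\in\mathbb R,
\end{equation}
solves \eqref{modes} with $\lambda=1+\ve^2$ for all small complex $\ve$. In particular, \eqref{KG} has a breather of every frequency $\omega<1$ sufficiently close to $1$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{Qprop}]
For $n=\pm1$, equation \eqref{diff} says that $K_1(f)=f_{1,1}=0$ and $a_{j,n}=f_{j+2,n}/(j(j+1))$. We use the latter formula to define $Q$ on these harmonics. For $|n|\ge3$, put $k=\sqrt{n^2-1}$. The unique solution of \eqref{diff} is
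\begin{equation}\label{late}
a_{j,n}=\frac{\Gamma(j)}{k^2(\im k)^{j-1}}\sum_{l\le j}f_{l,n}\frac{(\im k)^{l-1}}{\Gamma(l)}.
\end{equation}
The sum tends to $K_{|n|}(f)$, so the late coefficients grow factorially unless $K_{|n|}(f)=0$. In that case, $\sum_{l\le j}$ may be replaced by $-\sum_{l>j}$.

Let $J$ be an odd index at which $e_j=\Gamma(j)(kR)^{-j}$ is least. We define $Qf$ by \eqref{late} for $j<J$, and by \eqref{late} with this replacement for $j\ge J$. With respect to the normalised basis, the non-zero matrix entries of $Q$ have modulus $k^{-2}e_j/e_l$, where $l\le j<J$ or $J\le j<l$. In both cases $e_j\le e_l$. Moreover, $e_j\le e_{j+2}/4$ for $j\ge2kR$. The column sums are therefore $\cO(R/k)$, and for fixed $n$ they tend to zero as $l\to\infty$. Hence $Q$ is a norm limit of operators of finite rank. The stated equivalence is immediate from the construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
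Let $U$ be as in Proposition \ref{cont}. By \eqref{Uest} and Cauchy's estimates, its Laurent series has norm $\cO(1/R)$ in $\mathcal A$ once $\ve$ is small. We take $R$ so large that this is well within the radius of convergence of $N$. Then $h=\Pi U$ lies in $\mathcal H$, and $U=\mathcal P_\mu h$ by Liouville's theorem. Thus $h$ satisfies
\begin{equation}\label{system}
h=Q\mathcal F(h,\mu),\qquad K_n(\mathcal F(h,\mu))=0,\quad n=1,3,\ldots.
\end{equation}
Since $Q$ is compact, a subsequence of these $h$ converges to a solution $h^0$ of \eqref{system} with $\mu=0$. Taking $|z|=\ve^{-1/2}$ in \eqref{Uest} shows that $h^0=-4\im z^{-1}\cos t+\cO(z^{-3})$.

The derivative $D$ of $\mathcal F(\cdot,0)$ at $h^0$ is multiplication by $N'(h^0)=8z^{-2}\cos^2t+\cO(z^{-4})$. We claim that $w=0$ is the only solution in $\mathcal H$ of $w_{zz}-w_{tt}-w=Dw$. By \eqref{diff}, the leading term of a non-zero solution would be a multiple of $z^{-j}\cos t$. Comparing the coefficients of $z^{-j-2}\cos t$ then gives $j(j+1)=6$, which is impossible for odd $j$.

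The operator $I-QD$ is Fredholm of index zero; let $d$ be the dimension of its kernel. By the claim and Proposition \ref{Qprop}, we can choose $n_1,\ldots,n_d$ so that the functionals $K_{n_l}\circ D$ have no common non-zero null vector in this kernel. Let $w_1,\ldots,w_d$ span a complement of the range. The left-hand side of
\[
h-Q\mathcal F(h,\mu)+\sum_{l=1}^dK_{n_l}(\mathcal F(h,\mu))w_l=0
\]
then has an invertible $h$-derivative at $(h^0,0)$. Its zeros near that point form a holomorphic curve $h(\mu)$, which contains the tail of our subsequence. Each holomorphic function $K_n(\mathcal F(h(\mu),\mu))$ therefore has zeros accumulating at $\mu=0$, and vanishes identically. Hence $h(\mu)$ satisfies \eqref{system} for all small $\mu$.

By \eqref{Usym}, the coefficients $a_{j,n}(\mu)$ of $h(\mu)$ are imaginary along the subsequence, and so for all real $\mu$. Setting $z=x-x_*$ in \eqref{period} gives \eqref{series} with $b_l=\im\sum_na_{2l+1,n}\e^{\im nt}$. The bound for $\partial_t^2b_l$ follows from \eqref{diff}.
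\end{proof}

\section{Continuation of the connection coefficients}\label{sec4}

In this section, we assume that \eqref{KG} has small single-bump breathers, and that $G$ continues analytically to an interval $[0,\rho)$ on which $G(s)/s$ is increasing. The substitution $\ve=\im\kappa$, $x=-\im y$, $u=\im v$ turns \eqref{modes} into the elliptic equation
\begin{equation}\label{ell}
-\Delta v=\lambda G(v),\qquad\lambda=1-\kappa^2.
\end{equation}
Let $\Sigma=\{(y,t):|t|<\frac\pi2\}$. We call $(\lambda,v)$ a \emph{ground state} if $0<\lambda<1$ and $v$ is a solution of \eqref{ell} in $\Sigma$ that is even in $y$ and in $t$, vanishes on $\partial\Sigma$ and at infinity, and satisfies
\[
0<v<\rho,\qquad v_y<0\ \text{ for }y>0,\qquad v_t<0\ \text{ for }t>0.
\]
Odd reflection extends $v$ to a smooth symmetric function. Since $\lambda<1$, this function and its derivatives decay exponentially. We write $L=-\Delta-\lambda G'(v)$, with Dirichlet conditions on $\partial\Sigma$. The essential spectrum of $L$ is $[1-\lambda,\infty)$. The \emph{index} of $v$ is the number of negative eigenvalues of $L$ on functions that are even in $y$ and $t$.

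For small $\kappa>0$, the series \eqref{series} gives a ground state. Indeed, $|\cos nt|\le n|\cos t|$ and $|\sin nt|\le n|\sin t|$ for odd $n\ge1$. Together with Cauchy's estimates for the derivatives of $\sech$, this shows that $v$, $v_y$ and $v_t$ are $1+\cO(\kappa^2)$ times the corresponding quantities for $4\kappa\sech(\kappa y)\cos t$. In particular, $v(0,0)=4\kappa+\cO(\kappa^3)$.

The next proposition adapts to the strip a nodal argument used for bounded planar domains by Dancer \cite{Da} and by Holzmann and Kielh\"ofer \cite{HK}.

\begin{proposition}\label{local}
Let $(\lambda,v)$ be a ground state. Suppose that $\psi$ is even in $y$ and $t$, vanishes on $\partial\Sigma$, at infinity and at the origin, and satisfies $L\psi=\beta G(v)$ with $\beta\in\mathbb R$. Then $\psi=0$ and $\beta=0$. Consequently, the ground states uniformly close to $(\lambda,v)$ form an analytic curve, parametrised by $M=v(0,0)$.
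\end{proposition}

The ground states obtained from \eqref{series} thus extend to a maximal analytic branch $(\lambda(M),v_M)$, $0<M<M_*\le\rho$. A general solution of \eqref{ell} contains the exponentials $\e^{-k_ny}$, $n\ge3$, in its expansion at infinity. By \eqref{period}, they are absent for small $M$. We show that they are absent along the whole branch.

\begin{proposition}\label{pure}
For $0<M<M_*$, there is an asymptotic expansion
\begin{equation}\label{vexp}
v_M\sim\sum_{j=1,3,\ldots}c_j(t,M)\e^{-j\kappa y},\qquad y\to+\infty,
\end{equation}
whose coefficients are analytic in $M$. The function $\lambda(M)$ is strictly decreasing, and the index of $v_M$ is bounded.
\end{proposition}

The exponent $j\kappa$ coincides with $k_3$ when $\lambda$ equals
\[
\lambda_j=\frac{j^2-9}{j^2-1},\qquad\tfrac23=\lambda_5<\lambda_7<\cdots<1.
\]
These are among the poles found in \cite{K}. At such a point, \eqref{vexp} imposes an algebraic condition on $g_3,\ldots,g_j$.

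\begin{proposition}\label{alt}
If $G\ne\sinh$, then $\lambda(M)>\frac23$ along the whole branch, and $M_*=\rho$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{local}]
In each of the four half-strips $\Sigma\cap\{\pm y>0\}$ and $\Sigma\cap\{\pm t>0\}$, either $|v_y|$ or $|v_t|$ is a positive solution of $L\phi=0$. Hence
\begin{equation}\label{stable}
\int\left(|\nabla\phi|^2-\lambda G'(v)\phi^2\right)\ge0\quad\text{for $\phi$ in $H_0^1$ of any half-strip.}
\end{equation}
We may assume that $\beta\ge0$. Since $L(yv_y+tv_t)=2\lambda G(v)$, the function
\[
Z=\psi-\frac\beta{2\lambda}(yv_y+tv_t)
\]
satisfies $LZ=0$. It is even in both variables, decays exponentially, vanishes at the origin, and is non-negative on $\partial\Sigma$.

Suppose that $Z\not\equiv0$. Its leading term at the origin is then a multiple of $\Re(y+\im t)^{2l}$ with $l\ge1$. Thus $Z$ changes sign in every half-strip, and there are components $\mathcal N_\pm$ of $\{\pm Z>0\}$ whose closures contain the origin.

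Let $\mathcal N$ be a component of $\{Z\ne0\}$ on whose boundary $Z$ vanishes. It cannot lie in a half-strip. Otherwise $|Z|1_{\mathcal N}$ would give equality in \eqref{stable}, so it would be a non-negative solution there, and hence positive in the whole half-strip. Therefore $\mathcal N$ meets both axes. By symmetry, it contains a closed curve winding round the origin.

This applies to $\mathcal N_-$ and gives a curve $\gamma_-$. The component $\mathcal N_+$ is enclosed by $\gamma_-$, so the argument applies to it as well, and gives a curve $\gamma_+$ that encloses $\mathcal N_-$. Each curve then encloses the other, which is absurd. Hence $Z\equiv0$. As $v_t\ne0$ on $\partial\Sigma$ by Hopf's lemma, we obtain $\beta=0$ and $\psi=0$.

Now consider the analytic map $(\lambda,v)\mapsto(v-\lambda(-\Delta)^{-1}G(v),v(0,0))$ on even continuous functions vanishing on $\partial\Sigma$ and at infinity. Its derivative is Fredholm of index zero, because $\lambda<1$ and $G'(v)\to1$ at infinity. We have just shown that it is injective, so the inverse function theorem gives an analytic curve of solutions.

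It remains to check the sign conditions. The functions $v$, $-v_y$ and $-v_t$ are positive Dirichlet eigenfunctions, with eigenvalue $0$, of $-\Delta-\lambda G(v)/v$ on $\Sigma$, of $L$ on $\Sigma\cap\{y>0\}$, and of $L$ on $\{0<t<\pi\}$, respectively. In each case, $0$ is the lowest eigenvalue, and it is simple and isolated. For a nearby solution, $0$ is still an eigenvalue, so it is still the lowest one. The signs are therefore preserved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pure}]
The analytic function $\lambda(M)$ is not constant. Fix an even integer $s_0\ge2$. Since $|n|-1<k_n<|n|$ for odd $n$, no $k_n$ ever equals $s_0$. Call $M$ \emph{good} if $v_M$ differs from a finite sum of the form \eqref{vexp} by $\cO(\e^{-s_0y})$. Small $M$ are good. Let $M_0<M_*$, and suppose that all $M<M_0$ are good. We show that the expansion holds near $M_0$, with holomorphic coefficients. This will prove \eqref{vexp}.

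Put $\kappa_0=\kappa(M_0)$, and let $j_0$ be the largest odd integer with $j_0\kappa_0\le s_0$. We prove the following for $j=-1,1,\ldots,j_0$. Let $s<(j+2)\kappa_0$ and $s\le s_0+\frac14$. Then, uniformly for $M$ in some complex neighbourhood of $M_0$,
\begin{equation}\label{induct}
v_M=\sum_{1\le l\le j}c_l\e^{-l\kappa y}+\cO(\e^{-sy}),\qquad y\ge0,
\end{equation}
where $l$ is odd and the $c_l$ are holomorphic in $M$. For $j=-1$, this follows from
\begin{equation}\label{green}
v_n(y)=\frac\lambda{2k_n}\int_{-\infty}^\infty\e^{-k_n|y-y'|}(G(v)-v)_n(y')\id y',
\end{equation}
since $\|G(v)-v\|/\|v\|$ is uniformly small for large $|y'|$ and $M$ near $M_0$.

Assume the assertion for $j-2$, and let $w$ be the remainder in that case. We may increase $s$ so that $s>j\kappa_0$ and $s\ne k_n(M_0)$ for all $n$. Since $G(v)-v$ is odd and vanishes to third order, substitution into \eqref{ell} gives
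\[
-w_n''+k_n^2w_n=d_{j,n}\e^{-j\kappa y}+f_n,\qquad f=\cO(\e^{-sy}).
\]
Here $d_j$ is the coefficient of $X^j$ in $\lambda G\big(\sum_{l\le j-2}c_lX^l\big)$. The terms with smaller exponents cancel, because $w$ decays faster than they do.

For the harmonics with $k_n(M_0)>s$, we put $c_{j,n}=d_{j,n}/(k_n^2-j^2\kappa^2)$. The Dirichlet Green function of the half-line shows that the sum of $|w_n-c_{j,n}\e^{-j\kappa y}|$ over these $n$ is $\cO(\e^{-sy})$.

There remain finitely many $n$, and for these $k_n(M_0)<\min(s,s_0)$. Consider the Mellin transform $\widetilde w_n(\zeta)=\int_0^\infty w_n\e^{\zeta y}\id y$ with respect to the variable $\e^y$. Integration by parts gives
\[
(k_n^2-\zeta^2)\widetilde w_n(\zeta)=\frac{d_{j,n}}{j\kappa-\zeta}+\Phi_n(\zeta),\qquad\Phi_n(\zeta)=\widetilde f_n(\zeta)-w_n'(0)+\zeta w_n(0),
\]
where $\Phi_n$ is holomorphic in $M$ and in $\Re\zeta<s$. The pole at $\zeta=k_n$ is governed by the connection coefficient
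\[
K_{j,n}(M)=d_{j,n}+(j\kappa-k_n)\Phi_n(k_n),
\]
which is holomorphic near $M_0$. We claim that it vanishes identically. If $j=|n|=1$, this is clear, since $d_1=0$ and $k_1=\kappa$. If $|n|=1<j$, then $\widetilde w_n$ is regular at $k_1$ by the decay of $w$. If $|n|\ge3$, take a good $M$ for which $\lambda$ is irrational. Then $k_n$ is not a multiple of $\kappa$, so $\widetilde w_n$ is regular at $k_n$ and $K_{j,n}(M)=0$. Such $M$ accumulate at $M_0$, which proves the claim.

Put $c_{j,n}=\Phi_n(k_n)/(k_n+j\kappa)$. By the claim, $r=w_n-c_{j,n}\e^{-j\kappa y}$ satisfies $-r''+k_n^2r=f_n$ and $r'(0)-k_nr(0)=\widetilde f_n(k_n)$. Since $r$ decays, it follows that
\[
r(y)=-\int_y^\infty\frac{\sinh k_n(y'-y)}{k_n}f_n(y')\id y'=\cO(\e^{-sy}).
\]
This completes the induction. Taking $j=j_0$ and $s=s_0$ in \eqref{induct} gives the required expansion near $M_0$.

The coefficients satisfy
\begin{equation}\label{crec}
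\left(n^2-\lambda-j^2(1-\lambda)\right)c_{j,n}=d_{j,n}.
\end{equation}
Hence $c_1=\alpha(M)\cos t$. Here $\alpha>0$ by \eqref{green}, because $G(s)>s$ for $s>0$. For irrational $\lambda$, the recurrence \eqref{crec} determines all the other coefficients:
\begin{equation}\label{rational}
c_{j,n}=\alpha^jC_{j,n}(\lambda),
\end{equation}
where $C_{j,n}$ is a rational function that depends only on $g_3,\ldots,g_j$.

Suppose that $\lambda(M)$ is not monotone. Then it takes the same irrational value at two points $M_1\ne M_2$. By \eqref{rational}, a translate of $v_{M_1}$ has the same expansion as $v_{M_2}$. Their difference $w$ is bounded, decays faster than any exponential as $y\to+\infty$, and satisfies $|(\Delta+\lambda)w|\le C|w|$. If $\Re\zeta=s$ is an even integer with $s\ge2$, then $|k_n^2-\zeta^2|\ge s/2$ for all odd $n$. Plancherel's theorem gives
\[
\|\e^{sy}w\|_{L^2(\Sigma)}\le\frac{2C}s\|\e^{sy}w\|_{L^2(\Sigma)},
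\]
so $w=0$. This contradicts $M_1\ne M_2$. Thus $\lambda(M)$ is strictly decreasing, as it is near $M=0$.

Finally, let a dot denote differentiation in $M$, so that $L\dot v=\dot\lambda G(v)$ and $\dot v(0,0)=1$. By Proposition \ref{local}, the even kernel of $L$ is trivial except at the isolated zeros of $\dot\lambda$, where it is spanned by $\dot v$. At such a point $\int G(v)\dot v\ne0$. Otherwise $L\psi=G(v)$ would have an even solution, and $\psi-\psi(0,0)\dot v$ would contradict Proposition \ref{local}. Near this point, the small eigenvalue $\tau$ of $L$ and its eigenfunction $\phi$ satisfy
\[
\tau\int\phi\dot v=\dot\lambda\int\phi G(v)
\]
(cf.~\cite{CR}), and neither integral vanishes. As $\dot\lambda$ does not change sign, neither does $\tau$. The index is therefore constant away from the zeros of $\dot\lambda$, and is no larger at them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alt}]
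Let $j\ge5$ be the first odd index with $g_j\ne1/j!$. Denote by $C^*_{j,n}$ the rational functions \eqref{rational} that belong to $\sinh$. By \eqref{SG}, the corresponding ground states are
\[
v=4\artanh\left(\kappa\sech(\kappa y)\cos t\right),\qquad0<\kappa<1,
\]
with $\alpha=8\kappa$. Hence the $C^*_{j,n}$ have no poles in $(0,1)$. The recurrences \eqref{crec} for $G$ and for $\sinh$ agree below order $j$. At order $j$, they differ by the term $\lambda(g_j-1/j!)\alpha^j\cos^jt$. Therefore
\[
C_{j,3}(\lambda)=C^*_{j,3}(\lambda)+2^{-j}\binom j{(j-3)/2}\frac{\lambda(g_j-1/j!)}{(j^2-1)(\lambda-\lambda_j)}
\]
has a pole at $\lambda_j$. Since $c_{j,3}/\alpha^j$ is analytic along the branch, $\lambda(M)$ never equals $\lambda_j$. Thus $\lambda(M)>\lambda_j\ge\frac23$.

Suppose now that $M_*<\rho$. As $M\to M_*$, we have $\lambda(M)\to\lambda_*\in[\frac23,1)$. By elliptic estimates, a subsequence of the $v_M$ converges locally in $C^2(\overline\Sigma)$ to a solution $v_*$ with $v_*(0,0)=M_*$. As $y\to+\infty$, this solution decreases to a function $\varphi(t)\ge0$ with $-\varphi''=\lambda_*G(\varphi)$ and $\varphi(\pm\frac\pi2)=0$.

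Put $V(s)=\int_0^sG$. For a ground state, $\int(v_t^2-v_y^2-2\lambda V(v))\id t$ is independent of $y$, and hence zero. Passing to the two limits, we obtain
\[
2\lambda_*\int V(\varphi)\id t=\int\varphi'^2\id t=\lambda_*\int\varphi G(\varphi)\id t.
\]
But $2V(s)<sG(s)$ for $s>0$, because $G(s)/s$ is increasing. So $\varphi=0$. By monotonicity in $|y|$, the convergence to $v_*$ is then uniform. By the strong maximum principle, $(\lambda_*,v_*)$ is a ground state. Proposition \ref{local} extends the branch beyond $M_*$, which is a contradiction.
\end{proof}

\section{Rigidity theorems}\label{sec5}

We now drop the normalisation $g_3=\frac16$ and state our main results.

\begin{theorem}\label{main}
Let $F$ be odd and real-analytic near the origin, with $F'(0)=1$ and $F'''(0)<0$. Suppose that $G(s)=-\im F(\im s)$ continues analytically to $[0,\rho)$, that $G(s)/s$ is increasing and unbounded there, and that \eqref{Ha} or \eqref{Hb} holds. Then \eqref{KG} has small single-bump breathers if and only if $F(u)=\nu^{-1}\sin\nu u$ for some $\nu>0$.
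\end{theorem}

Near the sine, only a bounded segment of the imaginary axis is needed.

\begin{theorem}\label{near}
There are absolute constants $M_0,\eta_0>0$ such that the conclusion of Theorem \ref{main} also holds whenever $G$ continues analytically to $[0,M_0]$ and $|G'''(s)-\cosh s|\le\eta_0$ on this interval.
\end{theorem}

\begin{remark}
In contrast with \cite{BMW,D1,D2}, Theorem \ref{near} concerns an individual nonlinearity at a finite distance from the sine, and it requires only a sequence of breathers. On the other hand, the perturbations in \cite{D1,D2} need not be odd, and need only be analytic near the origin.
\end{remark}

Both theorems use the following estimate, which is in the spirit of Brezis and Merle \cite{BM}. We write $D_r$ for the disc of radius $r$ about the origin, and $\overline v(r)$ for the mean of $v$ on its boundary.

\begin{proposition}\label{apriori}
Let $G(s)/s$ be increasing and unbounded, and let \eqref{Ha} hold. Then there is an $M>0$ for which \eqref{ell} has no solution in $\Sigma$ with $\frac23\le\lambda\le1$ and $0\le v\le v(0,0)=M$.
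\end{proposition}

\begin{proof}[Proof of Proposition \ref{apriori}]
Suppose that such a solution $v$ is given for every $M$. Testing \eqref{ell} with the first Dirichlet eigenfunction $\phi$ of $D_{3/2}$ gives $\int G(v)\phi\le C\int v\phi$. Since $G(s)/s\to\infty$, it follows that
\[
m_M(r):=\lambda\int_{D_r}G(v)\le C,\qquad r\le1,
\]
uniformly in $M$. Put
\[
m=\lim_{r\to0}\limsup_{M\to\infty}m_M(r),\qquad b_*=\limsup_{s\to\infty}s^{-1}\log G(s)<\infty.
\]
For $r<\frac13$, the Green function of $D_1$ shows that $v\ge\frac{m_M(r)}{2\pi}\log\frac1{3r}$ in $D_r$. Hence $r^2G\big(\frac m{2\pi}\log\frac1{3r}\big)\le C$, and so $b_*m\le4\pi$.

Fix $\eta\in(0,1)$ and put $b=b_*+\eta$. Choose $r_1<1$ with $m_M(r_1)\le m+\eta$ for all large $M$. As $G(s)\e^{-bs}\to0$, there are arbitrarily large $M$ such that this function attains its minimum over $[1,M]$ at $M$. For these $M$,
\[
G(s)+G(1)\ge G(M)\e^{b(s-M)},\qquad0\le s\le M.
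\]
Let $r_0=G(M)^{-1/2}$. For $r\le r_1$, we have $-2\pi r\overline v'(r)=m_M(r)\le\min(\pi r^2G(M),m+\eta)$. Therefore
\[
\overline v(r)\ge M-\frac14-\frac{m+\eta}{2\pi}\log\frac r{r_0},\qquad r_0\le r\le r_1.
\]
Jensen's inequality now yields
\[
C\ge\int_{D_{r_1}}(G(v)+G(1))\ge2\pi\e^{-b/4}\int_1^{r_1/r_0}r^{1-b(m+\eta)/(2\pi)}\id r,
\]
with $C$ independent of $M$ and $\eta$. Let $M\to\infty$, and then $\eta\to0$. The exponent tends to a limit that is at least $-1$, so the right-hand side is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Sufficiency follows from \eqref{SG}. For necessity, note that the hypotheses are invariant under scaling of $u$, so we may take $g_3=\frac16$. Suppose that $G\ne\sinh$. By Propositions \ref{pure} and \ref{alt}, for every $M<\rho$ there is a ground state with maximum $M$, with $\lambda>\frac23$, and with index at most a fixed $i_0$. Under \eqref{Ha}, this contradicts Proposition \ref{apriori}.

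Assume \eqref{Hb}. Consider the annuli $D_r\setminus D_{r/2}$, $r=\frac12,\frac14,\ldots$, and the positive measure with density $\lambda G'(v)$. Applying \eqref{stable} to four scaled cut-off functions shows that each annulus has mass at most a constant $C_0$. Given a block of consecutive annuli, take a radial function equal to $1$ on the block and falling linearly to $0$ across the two adjacent annuli. Its Dirichlet integral is a constant $C_1$.

If the mass of $D_{1/2}$ exceeded $(i_0+1)(C_1+3C_0)$, there would be $i_0+1$ blocks of mass greater than $C_1$, separated from each other by two annuli. The corresponding test functions would force the index to exceed $i_0$. Thus $w=\rho-v$ satisfies
\[
\int_{D_{1/2}}w^{-q-1}\le C
\]
uniformly in $M$. Since $G(v)\le Cw^{-q}$, H\"older's inequality gives
\[
2\pi r\overline w'(r)=\lambda\int_{D_r}G(v)\le Cr^{2/(q+1)},\qquad\text{so}\qquad\overline w(r)\le\rho-M+Cr^{2/(q+1)}.
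\]
By Jensen's inequality, $\int_0^{1/2}(\rho-M+Cr^{2/(q+1)})^{-q-1}r\id r$ is then bounded. But this integral tends to infinity as $M\to\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Let $M_0$ be given by Proposition \ref{apriori} for $\sinh$. If $\eta_0<1$, then $G$ is strictly convex on $[0,\rho)$ for some $\rho>M_0$, so $G(s)/s$ is increasing there. Suppose that no $\eta_0$ has the stated property. Then there are counterexamples $G$ converging to $\sinh$ in $C^3[0,M_0]$. By Proposition \ref{alt}, applied after scaling, each has a ground state with maximum $M_0$ and $\lambda>\frac23$. A locally convergent subsequence of these contradicts the choice of $M_0$.
\end{proof}

\section{Applications}\label{sec6}

\subsection{Entire nonlinearities of exponential type}
Let $F$ be an odd entire function of exponential type with $F'(0)=1$, $g_3>0$ and $g_j\ge0$ for all $j$. Then $G(s)/s$ increases to infinity and \eqref{Ha} holds. Thus the sines are the only such functions that admit small single-bump breathers.

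By Hadamard's factorisation theorem, the conditions on the $g_j$ hold if $F$ is nonlinear and has only real zeros. In particular, there are no small single-bump breathers about $u=0$ for the cubic equation or the $\phi^6$ model,
\[
F(u)=u-u^3,\qquad F(u)=u(1-u^2)(1-3u^2),
\]
or for any other nonlinear odd polynomial with real zeros. The conditions also hold for every mixture
\[
F(u)=\int\frac{\sin\nu u}\nu\id\pi(\nu),
\]
where $\pi$ is a compactly supported probability measure on $(0,\infty)$. Such an equation has small single-bump breathers precisely when $\pi$ is a point mass. This includes the double sine-Gordon equation $u_{tt}-u_{xx}+\sin u+\beta\sin2u=0$, which has none for any $\beta>0$.

\subsection{Saturating nonlinearities}
For $F(u)=\tanh u$ and $F(u)=u(1+u^2)^{-q}$ with $q>0$, we have $G(s)=\tan s$ and $G(s)=s(1-s^2)^{-q}$, respectively. These functions have non-negative Taylor coefficients and satisfy \eqref{Hb}. Hence none of these equations has small single-bump breathers.

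\section{Discussion}\label{sec7}

We have proved that small single-bump breathers characterise the sine-Gordon equation in an explicit class of odd nonlinearities. The proof never evaluates the leading Stokes constant. It shows instead that the connection coefficients cannot all vanish identically in the frequency, and so it also covers equations for which that constant happens to be zero.

We have not settled the question for all analytic nonlinearities. If $G(s)/s$ is not monotone, the branch of Section \ref{sec4} may end before $\lambda=\frac23$, in a front joining zero to a state independent of $y$. Passing such a point appears to require complex solutions, for which the maximum principle is unavailable. If $F$ is not odd, $G$ is not real, and the same difficulty arises at once. The case $F'''(0)=0$ is also not treated.

Finally, condition \eqref{bump} was used only to locate the centre of symmetry in Proposition \ref{cont}. Without it, a small breather could consist of several distant bumps, as in \cite{KM}, whose radiation cancels exactly. Our argument does not exclude this.

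\appendix
\section{The decaying solution in a sector}\label{app}

\begin{proof}[Proof of Proposition \ref{sector}]
The constants $c$ and $C$ below depend on $B$ and $F$, but not on $R_0$ or $\ve$. The sides of $\Omega$ have slopes of modulus between $1/(2B)$ and $1$. Hence, for $x\in\Omega$ and $s\ge0$,
\begin{equation}\label{geom}
E\le C,\qquad W\le C/R_0,\qquad|S|\le CWE,\qquad|x+s\pm x_*|\ge c(|x\pm x_*|+s).
\end{equation}
Write $u=2(2S+p)\cos t+w$, where $w$ is symmetric and $w_{\pm1}=0$. Since $S''=\ve^2S-2S^3$, equation \eqref{modes} is equivalent to
\[
w_n''+k_n^2w_n=\lambda N(u)_n\quad(|n|\ge3),\qquad p''-\ve^2p+6S^2p=f:=\lambda N(u)_1+4S^3+6S^2p.
\]
We use the norm $[w]=\sup_\Omega\|w\|/(W^3E^2)$ on holomorphic functions. Suppose that $[w]<C_1$ and $[p]<C_2$, and that $R_0$ is large in terms of $C_1$ and $C_2$. Expanding $N$ then gives
\begin{equation}\label{sources}
[\lambda N(u)]\le C,\qquad|f|\le C(1+C_1)W^5E^2.
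\end{equation}

We solve the equations for $w_n$ by \eqref{volterra}, integrating the two terms containing $\e^{\pm\im k_n(y-x)}$ along the rays $y=x+s(1\pm\im/(2B))$. These rays lie in $\Omega$, and the kernels are $\cO(\e^{-s/B})$ on them, uniformly in $n$. The gradient of $\log(W^3E^2)$ is $\cO(1/R_0)$. For large $R_0$, this solution operator therefore has norm at most $C$.

In the variable $X=\ve x$, the homogeneous equation for $p$ has the solutions
\[
\psi_1=\sech X\tanh X,\qquad\psi_2^\pm=\cosh X-3\sech X+3\left(X\mp\tfrac{\pi\im}2\right)\psi_1,
\]
with Wronskian $2$. The function $\psi_2^\pm$ has a zero of order three at $\pm\pi\im/2$. Thus, in the part of $\Omega$ where $\pm\Im x\ge0$,
\[
|\psi_1|\le CE(W/\ve)^2,\qquad|\psi_2^\pm|\le CE^{-1}(\ve/W)^3.
\]
We solve for $p$ by
\[
p(x)=\frac1{2\ve}\int_0^\infty\left(\psi_1(X)\psi_2^\pm(X+\ve s)-\psi_2^\pm(X)\psi_1(X+\ve s)\right)f(x+s)\id s.
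\]
The kernel does not depend on the choice of sign. Using \eqref{geom} and \eqref{sources}, we find that
\[
|p(x)|\le C(1+C_1)W(x)^2E(x)^2\int_0^\infty\e^{-\ve s}W(x+s)^2\id s\le C(1+C_1)W(x)^3E(x)^2.
\]

We have obtained a holomorphic map that sends the set $\{[w]<C_1,\,[p]<C_2\}$ into $\{[w]\le C,\,[p]\le C(1+C_1)\}$. Choose $C_1=2C$, then $C_2=2C(1+C_1)$, and then $R_0$. By the Earle--Hamilton theorem \cite{EH}, a holomorphic map of a bounded domain in a Banach space into a subset at positive distance from the complement has a fixed point. This fixed point is the required solution.
\end{proof}

\end{document}
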